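\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\g}{\mathfrak g}
\newcommand{\N}{\mathrm N}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}

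\title{Multiple polylogarithms at integral points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be the set of primes of a number field up to a bound. We show that if the bound is large in terms of the weight, the motivic Lie coalgebra of the ring of $S$-integers is spanned by multiple polylogarithms at $S$-integral points of the moduli spaces $\mathcal M_{0,m}$, and Goncharov's depth conjecture holds for this finite set of symbols. This gives the integral depth-1 conjecture of Dan-Cohen and Corwin, and finite dimensional Bloch complexes computing rational $K$-theory. The proof counts configurations of points on a line all of whose differences are $S$-units.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The motivic Lie coalgebra of a ring of $S$-integers}
Let $F$ be a number field with ring of integers $\cO$, and let $S$ be a finite set of primes. Mixed Tate motives over $\cO_S$ are governed by a graded Lie coalgebra $(\cL(\cO_S),\delta)$ over $\Q$ (see~\cite{DG}). It is the largest subcoalgebra of the motivic Lie coalgebra $\cL(F)$ whose weight $1$ part is $\cO_S^*\otimes\Q$. It is cofree with finite dimensional graded pieces, and the kernel of $\delta$ in weight $n\geq2$ is $K_{2n-1}(F)_\Q$.

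Following Goncharov~\cite{Gon94,Gon01}, one would like to describe such coalgebras by multiple polylogarithms. For a field, a concrete model was proposed by Greenberg, Kaufman, Li and Zickert~\cite{GKLZ}, and Kupers, Rudenko and Sierra~\cite{KRS} have proved that multiple polylogarithms span $\cL(F)$. Their theorem writes an element of $\cL(\cO_S)$ as a sum of terms which may each be ramified outside $S$. The motivic Chabauty--Kim algorithms for the unit equation~\cite{DCW,DC,DCC} ask for more, namely that each term be unramified, and they assume statements of this kind as conjectures. For $\Z$, $\Z[1/2]$ and a few cyclotomic rings, unramified generators are provided by Brown~\cite{Bro} and Deligne~\cite{Del}. We treat all number fields, one weight at a time.

\subsection{Integral symbols and depth}
Let
\begin{equation}
X_d(\cO_S)=\bigl\{(x_1,\dots,x_d)\in(\cO_S^*)^d \bigm| 1-x_i\cdots x_j\in\cO_S^*\text{ for all }i\leq j\bigr\}.
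\end{equation}
This is the set of $\cO_S$-points of $\mathcal M_{0,d+3}$. It is finite, since the unit equation has finitely many solutions. For a tuple in this set, we write $[x_1,\dots,x_d]_{n_1,\dots,n_d}$ for the class of the motivic multiple polylogarithm $\Li_{n_1,\dots,n_d}(x_1,\dots,x_d)$. We call it an \emph{integral symbol} of depth $d$ and weight $n_1+\dots+n_d$. As in~\cite{GKLZ}, $[x]_0$ denotes the class of $\log x$, so $[x]_1=-[1-x]_0$, and
\[
[x_1,\dots,x_d|t_1,\dots,t_d]=\sum_{n_i\geq1}[x_1,\dots,x_d]_{n_1,\dots,n_d}\,t_1^{n_1-1}\cdots t_d^{n_d-1}.
\]
By Goncharov's coproduct formula~\cite[Prop.~6.1]{Gon05}, in the form of~\cite[Cor.~1.3]{GKLZ}, the cobracket of this series is
\begin{equation}\label{eq:delta}
\begin{aligned}
&[x_1,\dots,x_d|t_1,\dots,t_d]\wedge\sum_pt_p[x_p]_0\\
&+\sum_{p=2}^d[x_p,\dots,x_d|t_p,\dots,t_d]\wedge[x_1,\dots,x_{p-1}|t_1,\dots,t_{p-1}]\\
&+\sum_{p<q}[\dots,x_p\cdots x_q,\dots|\dots,t_p,\dots]\wedge[x_{p+1},\dots,x_q|t_{p+1}-t_p,\dots,t_q-t_p]\\
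&+\sum_{p<q}(-1)^{q-p}[\dots,x_p\cdots x_q,\dots|\dots,t_q,\dots]\wedge[x_{q-1}^{-1},\dots,x_p^{-1}|t_q-t_{q-1},\dots,t_q-t_p].
\end{aligned}
\end{equation}
In the last two lines, the entries $p,\dots,q$ are merged into one. Only integral symbols and logarithms of $S$-units occur, so integral symbols lie in $\cL(\cO_S)$.

Let $\overline\cL=\cL(\cO_S)/\cL_1(\cO_S)$, and let $C_d\subset\overline\cL$ be the kernel of the $d$ times iterated cobracket. Equivalently, $C_d$ is the annihilator of all brackets of length $d+1$ in the dual Lie algebra. Thus $C_0=0$, and an element of weight $n$ lies in $C_{\lfloor n/2\rfloor}$. It follows from~\eqref{eq:delta} by induction that symbols of depth $d$ lie in $C_d$. Over a field, the converse is Goncharov's depth conjecture~\cite[Conj.~7.6]{Gon01}; see~\cite{GR,Rud,CGRR,MR,Cha} for results on it. Our main theorem is the converse over $\cO_S$. Write $S(y)$ for the set of primes of norm at most $y$.

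\begin{theorem}\label{thm:main}
Let $F$ be a number field, and let $n\geq2$ and $r\geq1$ be integers. Suppose that $y$ is sufficiently large and that $S(y)\subset S\subset S(y^r)$. Then, for every $d$, an element of $\cL_n(\cO_S)$ lies in $C_d$ if and only if it is a linear combination of integral symbols of depth at most $d$.

In particular, $\cL_n(\cO_S)$ is spanned by integral symbols of depth at most $n/2$.
\end{theorem}

For $F=\Q$, $S=S(y)$ and $d=1$, this gives the integral depth-1 conjecture of Dan-Cohen and Corwin~\cite[Conj.~2.3.6]{DCC}. That is, up to a given weight, and after inverting all primes below a suitable bound, logarithms and classical polylogarithms of integral points generate the functions on the Goncharov quotient of the motivic Galois group.

Let $U=\cO_S^*\otimes\Q$, and let $\cB_m\subset\cL_m(\cO_S)$ be the span of the $[x]_m$ with $x\in X_1(\cO_S)$.

\begin{corollary}\label{cor:bloch}
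For $y$ sufficiently large and $S$ as above, the Bloch complex
\begin{equation}\label{eq:bloch}
\cB_n\to\cB_{n-1}\otimes U\to\dots\to\cB_2\otimes\wedge^{n-2}U\to\wedge^nU
\end{equation}
is a quasi-isomorphic subcomplex of $\wedge^*(\cL(\cO_S))_n$. Its cohomology is $K_{2n-1}(F)_\Q$ in degree $1$, and is zero in all other degrees.
\end{corollary}

\begin{remark}
Taking the union over $y$ gives the corresponding statements for $F$. They do not in turn give Theorem~\ref{thm:main}. Over $F$ one may introduce auxiliary primes freely, and the elements $1-x_i\cdots x_j$ need only be nonzero. Over $\cO_S$ all of these elements must factor within $S$, and the largest primes of $S$ must be reached without using larger ones.
\end{remark}

\begin{remark}
Our lower bound for $y$ is not effective. It has to depend on $n$, since $X_1(\cO_S)$ is finite while the weight $n$ part of $C_1$ has unbounded dimension when $\dim U\geq2$. Also, the relations among our symbols are the motivic ones. We do not prove that the relations in $\cB_n$ come from functional equations of $\Li_n$, and we do not settle the speculation in~\cite{GKLZ} for general fields.
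\end{remark}

\subsection{Regulators}
Let $\mathrm L_k(z)$ be Zagier's single valued polylogarithm~\cite{Zag}. It is the real part for odd $k$, and the imaginary part for even $k$, of $\sum_{j<k}\frac{2^jB_j}{j!}\Li_{k-j}(z)\log^j|z|$. Let $\Sigma_k$ be the set of all archimedean places of $F$ for odd $k$, and the set of complex places for even $k$. For each place $v$ we fix an embedding $x\mapsto x_v$.

\begin{theorem}[Borel~\cite{Bor}, Beilinson--Deligne~\cite{BD}]\label{thm:borel}
For $k\geq2$ and $v\in\Sigma_k$ there is a linear map $r_v\colon\cL_k(F)\to\R$ with $r_v[x]_k=\mathrm L_k(x_v)$, and these maps induce an isomorphism $K_{2k-1}(F)\otimes\R\to\R^{\Sigma_k}$.
\end{theorem}

\subsection{Structure of the paper}
Section~\ref{sec:algebra} reduces Theorem~\ref{thm:main} to a vanishing theorem. It says that polynomials in the valuations of an integral point cannot cancel against single valued polylogarithms, except for local reasons. Section~\ref{sec:blocks} introduces $S$-units that are products of many independent random factors. In Section~\ref{sec:count} we count configurations whose differences have this form, and show that fixing a few factors hardly changes the count. Section~\ref{sec:gram} deduces the vanishing theorem by positivity.

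\begin{remark}
Zagier~\cite{Zag} observed that an abundance of solutions to the unit equation produces polylogarithm relations. Lagarias and Soundararajan~\cite{LS} and Harper~\cite{Har} counted smooth solutions of $a+b=c$ by the circle method. The elements that we use in depth $d$ follow Charlton, Gangl, Radchenko and Rudenko~\cite{CGRR}, who separate weights by extracting square roots. A bounded group of exceptional characters appears in Soundararajan's work on smooth numbers~\cite{Sou}. The replacement of an arithmetic function by a sieve model corrected by characters is as in~\cite{TT}. We do not use~\cite{KRS}.
\end{remark}

\section{Reduction to a vanishing theorem}\label{sec:algebra}

Let $V=\cO_S^*\otimes\R$. We write $x$ also for the image of an $S$-unit $x$ in $V$, and we regard $\Sym^jV$ as the space of symmetric tensors.

\subsection{Coordinates in depth 1}
Let $P=C_1$. Its weight $m$ part $P_m$ consists of the $\xi\in\cL_m(\cO_S)$ with $\delta\xi\in\cL_{m-1}\wedge\cL_1$. Let $W_m\subset\wedge^2V\otimes\Sym^{m-2}V$ be the span of the elements $(u\wedge u')\otimes u^{m-2}$.

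\begin{lemma}\label{lem:coordinates}
For $m\geq2$ there is an injective linear map
\[
P_m\otimes\R\to W_m\oplus\bigoplus_{k=2}^m\bigoplus_{v\in\Sigma_k}\Sym^{m-k}V
\]
which takes $[x]_m$ to the vector with components $(x\wedge(1-x))\otimes x^{m-2}$ and $\mathrm L_k(x_v)x^{m-k}$.
\end{lemma}

\begin{proof}
For $m\geq3$, regard $\delta$ as a map $\partial\colon P_m\to\cL_{m-1}\otimes U$. We examine the components of the identity $\delta^2=0$. The component with one factor of weight $1$ shows that $\partial$ lands in $P_{m-1}\otimes U$. The component with two such factors shows that $\partial^2$ is symmetric in them. Hence $\partial^{m-k}$ maps $P_m$ to $P_k\otimes\Sym^{m-k}U$. Finally, $\delta^2=0$ on $P_3$ shows that $(\delta\otimes1)\partial^{m-2}\xi$ is killed by the Koszul differential to $\wedge^3U\otimes\Sym^{m-3}U$. The Koszul complex is exact, so this element lies in $W_m$.

Send $\xi\in P_m\otimes\R$ to $(\delta\otimes1)\partial^{m-2}\xi$ and the elements $(r_v\otimes1)\partial^{m-k}\xi$. The value on $[x]_m$ follows from $\delta[x]_m=[x]_{m-1}\wedge[x]_0$. Suppose that $\xi$ maps to zero. Then $\partial^{m-2}\xi$ lies in $K_3(F)\otimes\Sym^{m-2}V$, so it vanishes by Theorem~\ref{thm:borel}. Hence $\partial^{m-3}\xi$ lies in $K_5(F)\otimes\Sym^{m-3}V$, and vanishes for the same reason. Continuing, we get $\xi=0$.
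\end{proof}

Let $F_\infty=F\otimes\R$ and $\Log z=(\log|z_v|)_v$. Let $\mathcal F$ be the set consisting of the constant function $1$ and the functions $z\mapsto\mathrm L_k(z_v)$ on $F_\infty$, with $2\leq k\leq n$ and $v\in\Sigma_k$.

\begin{lemma}\label{lem:independent}
The products of an element of $\mathcal F$ with a monomial in the coordinates of $\Log z$ and $\Log(1-z)$ are linearly independent on every nonempty open set.
\end{lemma}

\begin{proof}
A relation extends holomorphically to one in which the images $z_\sigma$ under the embeddings $\sigma\colon F\to\C$ are independent variables. The functions $\log z,\Li_1(z),\Li_2(z),\dots$ are algebraically independent over $\C$ (see e.g.~\cite{MPH}). If $\sigma$ belongs to $v\in\Sigma_k$, then $\Li_k(z_\sigma)$ occurs in $\mathrm L_k(z_v)$ with a nonzero constant coefficient, and occurs in no other element of $\mathcal F$ of weight at most $k$. The result follows by descending induction on $k$.
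\end{proof}

\subsection{The vanishing theorem}
\begin{definition}
A \emph{pattern} is a subset $\Pi\subset S\times\{1,\dots,d\}$ that contains no two elements of the form $(\p,i)$ and $(\p,i+1)$. We let $V_\Pi\subset V^{2d}$ be the space of $(u_1,u_1',\dots,u_d,u_d')$ such that $v_\p(u_i')=v_\p(u_i)$ for $(\p,i)\in\Pi$, and $v_\p(u_i')=0$ for $(\p,i)\notin\Pi$.
\end{definition}

\begin{theorem}\label{thm:vanishing}
Fix $F$, $n$, $d$ and $r$. Suppose that $y$ is sufficiently large and that $S(y)\subset S\subset S(y^r)$. For $\varphi\in\mathcal F^d$, let $Q_\varphi$ be a homogeneous polynomial on $V^{2d}$ of degree at most $n$. If
\begin{equation}\label{eq:relation}
\sum_\varphi Q_\varphi(x_1,1-x_1,\dots,x_d,1-x_d)\,\varphi_1(x_1)\cdots\varphi_d(x_d)=0
\end{equation}
on $X_d(\cO_S)$, then every $Q_\varphi$ vanishes on every $V_\Pi$.
\end{theorem}

We prove this in Sections~\ref{sec:blocks}--\ref{sec:gram}. We first derive its consequences.

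\begin{proposition}\label{prop:span}
For $S$ as in Theorem~\ref{thm:vanishing}, the weight $n$ part of $P^{\otimes d}$ is spanned by the tensors
\begin{equation}\label{eq:tensors}
\sum_{\substack{n_1+\dots+n_d=n\\ n_i\geq2}}[x_1]_{n_1}\otimes\dots\otimes[x_d]_{n_d},\qquad(x_1,\dots,x_d)\in X_d(\cO_S).
\end{equation}
\end{proposition}

\begin{proof}
Suppose that a nonzero functional kills these tensors. Extend it along the tensor products of the maps in Lemma~\ref{lem:coordinates}. Its value on~\eqref{eq:tensors} then has the form~\eqref{eq:relation}. For a given $\varphi$, different tuples $(n_1,\dots,n_d)$ contribute to $Q_\varphi$ in different multidegrees, and in the same total degree. So each $Q_\varphi$ is homogeneous, and some $Q=Q_\varphi$ is nonzero. Let $J$ be the set of $i$ with $\varphi_i=1$. Then $Q$ is independent of $u_i'$ for $i\notin J$. For $i\in J$ it is linear in $u_i'$, and vanishes when $u_i'=u_i$.

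Choose a basis of $V$ consisting of units of $\cO$ and, for each $\p\in S$, a vector $\epsilon_\p$ with valuation $1$ at $\p$ and $0$ elsewhere. For a tuple $w=(w_i)_{i\in J}$ of basis vectors, let $Q_w(u_1,\dots,u_d)$ be obtained by setting $u_i'=w_i$. Call $i$ a \emph{repetition} if $i,i+1\in J$ and $w_i=w_{i+1}=\epsilon_\p$ for some $\p$. We prove that $Q_w=0$ by induction on the sum of $2^i$ over the repetitions. This will contradict $Q\neq0$.

If there is no repetition, then $\Pi=\{(\p,i)\mid w_i=\epsilon_\p\}$ is a pattern. Take $u_i'=v_\p(u_i)\epsilon_\p$ when $w_i=\epsilon_\p$, take $u_i'=w_i$ for the other $i\in J$, and take $u_i'=0$ for $i\notin J$. This is a point of $V_\Pi$ for all $u_1,\dots,u_d$. By Theorem~\ref{thm:vanishing}, $Q_w$ times a nonzero monomial is zero, so $Q_w=0$.

If $i$ is a repetition, set $u_i'=u_i$ and $u_j'=w_j$ for $j\neq i$, and expand $u_i'$ in the basis. This expresses $v_\p(u_i)Q_w$ through the $Q_{w'}$ for which $w'$ differs from $w$ exactly at $i$. Such a $w'$ loses the repetition $i$, and can gain only the repetition $i-1$. So $Q_w=0$ by induction.
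\end{proof}

\subsection{Higher depth}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
The dual of $\overline\cL$ is a subalgebra of a free Lie algebra, so it is free. Hence $\bigoplus_dC_d/C_{d-1}$ is the cofree Lie coalgebra on $P$. It is spanned by words in $P$, its cobracket is antisymmetrized deconcatenation, and this cobracket is injective in length $d\geq2$.

We claim that the class of $[x_1,\dots,x_d|t,\dots,t]$ in $C_d/C_{d-1}$ is that of the word $[x_d|t]\otimes\dots\otimes[x_1|t]$. This is clear for $d=1$. In general, set all $t_i$ equal to $t$ in~\eqref{eq:delta}. The first line vanishes in $\overline\cL$. In the last two lines, the left factor lies in $C_{d-(q-p)}$. The right factor has weight $q-p$, so it lies in $C_{q-p-1}$. These lines therefore vanish in the associated graded. The remaining line is deconcatenation, and the claim follows by induction.

Up to reversal, the coefficient of $t^{n-d}$ in this word is~\eqref{eq:tensors}. By Proposition~\ref{prop:span}, integral symbols of depth $d$ span $C_d/C_{d-1}$ in weight $n$. Only the finitely many $d\leq n/2$ matter, and the theorem follows.
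\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bloch}]
We argue as in~\cite{Gon94}. For large $y$ we have $\cB_m=P_m$ for $2\leq m\leq n$. Filter $\wedge^*(\cL(\cO_S))$ by the number of factors of weight $1$. The associated graded is $\wedge^*(\overline\cL)\otimes\wedge^*U$. Since $\overline\cL$ is cofree, its cohomology is $(\Q\oplus P)\otimes\wedge^*U$. In weight $n$, this is the associated graded of the subcomplex~\eqref{eq:bloch}.
\end{proof}

\section{Random $S$-units}\label{sec:blocks}

Suppose that Theorem~\ref{thm:vanishing} fails for a sequence $y\to\infty$. For each $y$ we have a set $S$, a relation~\eqref{eq:relation}, and a pattern $\Pi$ such that some $Q_\varphi$ is nonzero on $V_\Pi$. A monomial involves at most $n$ primes. So there is $T_0\subset S$ with $|T_0|\leq n$ such that
\begin{equation}\label{eq:contra}
Q_\varphi\text{ is nonzero on }V_\Pi\cap(\cO_{T_0}^*\otimes\R)^{2d}.
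\end{equation}
We fix a nonprincipal ultrafilter on the sequence. Limits are taken along it, and assertions are understood to hold for all $y$ in some member of it. Put $\ell=\log y$.

\subsection{Notation and standard estimates}
Let $D=[F:\Q]$, let $|z|=\max_v|z_v|$, and let $\N$ denote the absolute norm. We normalize the measure $ds$ on $F_\infty$ so that $\cO$ has covolume $1$. Let $G$ be the identity component of $F_\infty^*$, with measure $ds/\N s$. Its group of unitary characters is $\widehat G\cong\R^{r_1+r_2}\times\Z^{r_2}$, and $|\xi|$ denotes the Euclidean length of $\xi\in\widehat G$. We refer to Fourier inversion on $G$ as Mellin inversion.

Let $\ee(z)=\exp(2\pi i\operatorname{Tr}z)$, and let $\T$ be the quotient of $F_\infty$ by the inverse different. A nonzero point of $\T$ killed by an ideal $\mathfrak a$ is at distance $\gg\N\mathfrak a^{-1/D}$ from $0$. The letter $\chi$ denotes a primitive character of a group $(\cO/\mathfrak f)^*$, extended by zero.

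We use the following standard tools (see~\cite{Hux} and~\cite[Ch.~6, 7]{IK}).
\begin{itemize}
\item \emph{The large sieve.} Let $(c_u)$ be supported on the $u\in\cO$ with $|u|\leq B$. If each ball of radius $1/B$ in $\T$ contains at most $J$ of the points $\theta_j$, then
\[
\sum_j\Bigl|\sum_uc_u\ee(\theta_ju)\Bigr|^2\ll JB^D\sum_u|c_u|^2.
\]
Likewise $\sum_\chi|\sum_uc_u\chi(u)|^2\ll B^D\sum_u|c_u|^2$, where the sum is over conductors of norm at most $B^{D/2}$.
\item \emph{The fundamental lemma.} Consider a sieve of bounded dimension by primes of norm at most $\ell^{O(1)}$. The indicator of the sifted set lies between two sums of divisibility conditions, with coefficients bounded by $1$ and moduli of norm at most $y$, whose mean values differ by $O(\ell^{-C})$ for every $C$.
\end{itemize}

\subsection{Configurations}
Consider the linear forms in $b=(b_0,\dots,b_d)$ given by
\begin{equation}
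f_i(b)=b_i,\qquad f_{ij}(b)=b_j-(-1)^{j-i}b_i\quad(0\leq i<j\leq d).
\end{equation}
Up to sign, these are the differences of the $d+2$ points $0,b_0,-b_1,b_2,\dots$. We therefore call their indices \emph{edges}, and we also number the edges as $e=1,\dots,E$, where $E=\binom{d+2}2$. Put
\begin{equation}\label{eq:xb}
x_i(b)=-b_{i-1}/b_i,\qquad\text{so that}\qquad1-x_{i+1}\cdots x_j=f_{ij}(b)/b_j.
\end{equation}
If all $f_e(b)$ are $S$-units, then $x(b)\in X_d(\cO_S)$. Let $Z\subset F_\infty^{d+1}$ be the nonempty open set where all $f_e$ take values in $G$.

\subsection{Blocks and their characters}
Let $\mathcal P_e$ be the set of primes $\p\notin T_0$ with $y^{2^{-e}}<\N\p\leq y^{2^{1-e}}$. These are disjoint subsets of $S$.

\begin{definition}
A \emph{block} of type $e$ and level $m$ is a random element $\beta$ of $\cO$, depending on $y$, with the following properties. All prime factors of $\beta$ are in $\mathcal P_e$, the element $\beta/y^m$ lies in a fixed compact subset of $G$, and each value has probability $O(\ell y^{-Dm})$.
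\end{definition}

Blocks exist for every integer $m\geq2$. Indeed, by the prime ideal theorem for the narrow principal class, there are $\gg y^{Dm}/\ell$ products of narrowly principal primes from $\mathcal P_e$ with norm in $[y^{Dm},2y^{Dm}]$. To see this, choose $2^eDm-2$ factors first, and then count the choices of one last factor. Now take one totally positive generator of each product, with conjugates of comparable size, and use the uniform distribution. Deleting a set of probability $o(1)$ from a block gives a block again.

A family of pairs $(\chi_j,\xi_j)$ is \emph{separated} if $|\xi_j/\xi_l|\geq1$ whenever $j\neq l$ and $\chi_j=\chi_l$.

\begin{lemma}\label{lem:bessel}
Let $\beta$ be a block of level $m$, let $\g$ be an ideal of norm at most $y^{m-2}$, and fix $C$. Let $(\chi_j,\xi_j)$ be a separated family. Suppose that each $\chi_j$ has conductor dividing $\g\q_j$ with $\N\q_j\leq\ell^C$, and that the $\xi_j$ lie in one ball of radius $\ell^C$. Then, for large $y$,
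\[
\sum_j|\E\,\chi_j(\beta)\xi_j(\beta)|^2\ll1,
\]
with a constant independent of $C$.
\end{lemma}

\begin{proof}
We use the Hal\'asz--Montgomery argument. By duality it suffices to show that $\E|\sum c_j\chi_j\xi_j(\beta)|^2\ll\sum|c_j|^2$. Let $\Xi(u)=(\sum_{\mathfrak d|u}\lambda_{\mathfrak d})^2$ be Selberg's weight, with $\N\mathfrak d\leq y^{2^{-E}}$. It equals $1$ on the block and has mean value $O(1/\ell)$. For a fixed nonnegative $w\in C_c^\infty(G)$, the expectation is therefore
\[
\ll\ell y^{-Dm}\sum_{u\in\cO}\Xi(u)w(u/y^m)\Bigl|\sum_jc_j\chi_j(u)\xi_j(u)\Bigr|^2.
\]
Each $\Xi\chi_j\overline\chi_l$ is a sum of $y^{O(1)}$ bounded functions with periods of norm at most $y^{m-1}$. By Poisson summation we may replace it by its mean value, with an error smaller than any power of $y$. The mean value is zero if $\chi_j\neq\chi_l$, and $O(1/\ell)$ otherwise. The integrals $\int w\,\xi_j\overline\xi_l$ decay rapidly in $|\xi_j/\xi_l|$, and the result follows from separation.
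\end{proof}

Suppose that $\g$ is prime to all $\mathcal P_e$. Let $\mathcal C(\g)$ be the group of sequences $\chi$, taken modulo the ultrafilter, whose conductor divides $\g\q$ with $\N\q\leq\ell^{O(1)}$. For such a $\chi$ and a sequence $\xi$ with $|\xi|\leq\ell^{O(1)}$, put $\mu(\chi,\xi)=\lim|\E\,\chi(\beta)\xi(\beta)|$.

\begin{lemma}\label{lem:gap}
In the situation of Lemma~\ref{lem:bessel}, the set $\cX(\beta)$ of $\chi\in\mathcal C(\g)$ with $\mu(\chi,1)=1$ is a finite group. For every $c>0$, the supremum of $\mu(\chi,\xi)$ over the pairs with $\chi\notin\cX(\beta)$ or $|\xi|\geq c$ is less than $1$.
\end{lemma}

\begin{proof}
A separated family with $\mu\geq1/2$ has bounded size. So there are finitely many pairs $(\chi_j,\xi_j)$ such that every pair with $\mu\geq1/2$ equals some $(\chi_j,\xi_j\zeta)$ with $|\zeta|\leq1$. On these pairs, $\mu$ is a continuous function of $\lim\zeta$.

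We have $\mu=1$ exactly when $\chi(\beta)\xi(\beta)$ is within $o(1)$ of a constant with probability $1-o(1)$. Such pairs form a group. For any of them $\xi$ tends to the trivial character, since otherwise its powers would contain an infinite separated family. Thus $\cX(\beta)$ is a finite group, and the last assertion follows by compactness.
\end{proof}

\subsection{Choice of parameters}\label{sec:choices}
We cannot show that the groups $\cX(\beta)$ are trivial. Instead, we arrange that their elements can only increase the count of configurations. The choices are made in the following order.

\emph{Step 1.} Let $\mathfrak t$ be the product of the primes in $T_0$. Choose blocks $\beta_e'$ of type $e$ and level $m'=rn+2$, and form the groups $\cX(\beta_e')\subset\mathcal C(\mathfrak t)$. A character of bounded order has bounded conductor exponents. Fix an even integer $h$ which is divisible by the orders of these groups, and is at least as large as all their conductor exponents.

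Call a character in one of these groups \emph{remote} if it is ramified at a prime outside $T_0$ whose norm tends to infinity. Let $T$ be the union of $T_0$, the primes of norm at most $d+1$, and the primes at which some non-remote character is ramified. Then $T\setminus T_0$ is a bounded set of primes.

\emph{Step 2.} Fix distinct primes $\p_1,\dots,\p_E\notin T$, independent of $y$. For these primes and those in $T$, let $\varpi_\p$ be the $h$th power of a generator of $\p^{h_F}$, where $h_F$ is the class number. Let $\Gamma_e$ be the group generated by $\varpi_{\p_e}$ and $(\cO^*)^h$. It is a fixed discrete cocompact subgroup of $G$.

For $\p\in T$, consider the open cone of $a\in\R_{>0}^{d+1}$ satisfying
\begin{equation}\label{eq:cone}
a_{i-1}<a_i\ \text{ if }(\p,i)\in\Pi,\qquad a_{i-1}>a_i\ \text{ if }(\p,i)\notin\Pi,\qquad a_i>a_j\ \text{ if }j\geq i+2.
\end{equation}
It is nonempty because $\Pi$ is a pattern: take $a_{i-1}-a_i$ equal to $-1$ in the first case and $3$ in the second. Choose in it a bounded integer translate of $\{0,\dots,n\}^{d+1}$, which we call the \emph{grid}. Put $a_{ij}=\min(a_i,a_j)$, which is a linear function on the cone. Each choice of grid points $a(\p)$ gives a tuple $g$ with entries
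\[
g_e=\prod_{\p\in T}\varpi_\p^{a_e(\p)}.
\]
There are boundedly many such tuples. Fix an integer $m_1\geq r$ with $\N g_e\leq y^{m_1-1}$ for all of them.

\emph{Step 3.} Let $\g$ be the product, over $\p\in T\cup\{\p_1,\dots,\p_E\}$, of the largest power of $\p$ of norm at most $y^{2E(Dm_1+1)}$. Choose $m$ with $\N\g\leq y^{m-2}$, and choose blocks $\beta_e$ of type $e$ and level $m$. The elements of $\cX(\beta_e)\subset\mathcal C(\g)$ have bounded order, so they lie in $\mathcal C(\mathfrak t)$. Put
\[
\cX_e=\cX(\beta_e)\cap\cX(\beta_e'),\qquad Y_e=\beta_e\beta_e',
\]
with the two blocks independent. After deleting sets of probability $o(1)$, every $\chi\in\cX_e$ is constant on both blocks. By Lemma~\ref{lem:gap}, applied to one block or the other, there is $\eta>0$ such that, for $\chi\in\mathcal C(\g)$ and $|\xi|\leq\ell^{O(1)}$,
\begin{equation}\label{eq:gap}
\lim|\E\,\chi(Y_e)\xi(Y_e)|\leq1-2\eta\qquad\text{if }\chi\notin\cX_e\text{ or }1\neq\xi\in\Gamma_e^\perp.
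\end{equation}

\emph{Step 4.} Let $k$ be a large multiple of $h$. Let $Y=(Y_{e,j})$ consist of $k$ copies of each $Y_e$, all independent, and put $H=y^{m_1+k(m+m')}$. Since $h$ divides $k$,
\begin{equation}\label{eq:trivial}
\chi(Y_{e,1}\cdots Y_{e,k})=1\qquad\text{for }\chi\in\cX_e.
\end{equation}
Nothing in the first three steps depends on $k$. From now on, implied constants are independent of $k$ unless we write $\ll_k$, and $o(1)$ refers to $y\to\infty$ with $k$ fixed.

\section{Counting configurations}\label{sec:count}

Fix a tuple $g$. For $W\in C_c^\infty(Z)$, let $\mathcal N_W(Y)$ be the sum of $W(b/H)$ over all $b\in F^{d+1}$ such that
\begin{equation}\label{eq:system}
f_e(b)\in\Gamma_e\,g_eY_{e,1}\cdots Y_{e,k}\qquad\text{for all }e.
\end{equation}
Let $d\sigma=ds/\prod_e\N f_e(s)$, a measure on $Z$.

\begin{proposition}\label{prop:count}
Fix finitely many functions $W$, and let $k$ be sufficiently large. After deleting sets of probability $o(1)$ from the blocks, the following holds. For each $g$ there is $\kappa=\kappa(y,k,g)>0$ such that
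\[
\E[\mathcal N_W\mid Y_I]=\kappa\Bigl(\int_ZW\,d\sigma+O(k^{-n-1})\Bigr)
\]
for each of these $W$, every subfamily $Y_I$ of at most $2n$ variables, and every value of $Y_I$.
\end{proposition}

The proof occupies this section. All estimates are uniform in $I$ and in the value of $Y_I$.

\subsection{A sum over a lattice}
Choose $\omega\in C_c^\infty(G)$ with $0\leq\omega\leq1$, equal to $1$ near every $f_e(\operatorname{supp}W)$. Let $c_e$ be the product of the fixed variables of type $e$, and $A_e$ the product of the remaining ones. For $\gamma=(\gamma_e)\in\prod\Gamma_e$, put
\[
\alpha_e=\gamma_eg_ec_e,\qquad t_e=\alpha_eA_e/H,\qquad M=\prod_e\alpha_e,\qquad M_e=M/\alpha_e.
\]
Only $O(k^D)$ elements $\gamma_e$ allow $\omega(t_e)\neq0$, and we consider only those. For them $\gamma_eg_e/y^{m_1}$ lies in a compact set depending on $k$. Comparing norms shows that $\varpi_{\p_e}$ has positive exponent in $\gamma_e$. Thus $\gamma_eg_e\in\cO$, and $(\prod\gamma_eg_e)^2$ divides $\g$. The conjugates of $\alpha_e$ are comparable up to constants depending on $k$. We have $|M|\leq y^{O(1)}$, with an exponent independent of $k$. Also, $A_e$ is prime to $M_e$.

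Fix $\gamma$. Let $\Lambda$ be the lattice of $b\in\cO^{d+1}$ with $\alpha_e\mid f_e(b)$ for all $e$. For functions $\phi_e$ on $\cO$, define
\[
\langle\phi_1,\dots,\phi_E\rangle=\frac{[\cO^{d+1}:\Lambda]}{H^{D(d+1)}}\sum_{b\in\Lambda}W(b/H)\prod_e\phi_e\bigl(f_e(b)/\alpha_e\bigr).
\]
Put
\[
\Phi_e(u)=\N(H/\alpha_e)\,\omega(\alpha_eu/H)\Pr[A_e=u].
\]
The contribution of $\gamma$ to $\E[\mathcal N_W\mid Y_I]$ is $\kappa_1\langle\Phi_1,\dots,\Phi_E\rangle$, where
\[
\kappa_1=H^{D(d+1-E)}\,\N M/[\cO^{d+1}:\Lambda].
\]
A prime outside $T$ divides at most one $\alpha_e$, and so contributes equally to $\N M$ and to the index. Hence $\kappa_1$ is independent of $\gamma$ and $Y_I$. A value of $A_e$ has $O_k(1)$ factorizations into blocks, so $\Phi_e\ll_k\ell^{2k}$.

For a summable function $\phi$ on $\cO$, let
\[
\|\phi\|_e=\sup_{u_0,\theta}\Bigl|\N(M/H)\sum_{u\equiv u_0\ (M_e)}\phi(u)\ee(\theta u)\Bigr|.
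\]

\begin{lemma}\label{lem:counting}
For each $e$ we have $|\langle\phi_1,\dots,\phi_E\rangle|\ll_k\|\phi_e\|_e\prod_{e'\neq e}\sup|\phi_{e'}|$.
\end{lemma}

\begin{proof}
Split $\Lambda$ into cosets of $M\cO^{d+1}$. Among the $d+2$ points of the configuration, take as origin one that is not on the edge $e$. On a coset, the other points are parametrized by $z_0,\dots,z_d\in\cO$ in boxes of side $\asymp_kH/|M|$. Separate the variables in $W$ by Fourier inversion, and fix all $z_i$ except the two, say $z$ and $z'$, that belong to $e$. No other edge involves both. What remains is a sum
\[
\sum_{z,z'}c(z)c'(z')\,\phi_e\bigl(u_0+M_e(z-z')\bigr).
\]
By Parseval's identity it is at most $\N(H/M)\|\phi_e\|_e\|c\|_2\|c'\|_2$. Summing over the fixed variables and the cosets gives the result.
\end{proof}

\subsection{The model}
Let $R$ be a large power of $\ell$, with exponent chosen after $k$. In this subsection and the next, we fix $e$ and omit it from $A$, $t$, $\alpha$ and $\Phi$.

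Let $\nu_e$ be the indicator of the elements prime to $M_e$ and to all primes of norm at most $R$, normalized to have mean value $1$. Then $\nu_e\ll\log R$, since $M_e$ has boundedly many prime factors. Let $\Omega$ be the set of $\chi$ whose conductor divides $\q\prod_{e'\neq e}(\gamma_{e'}g_{e'})^2$ for some $\q$ with $\N\q\leq R$. We take $R$ so large that $\Omega\supset\cX_e$.

\begin{lemma}\label{lem:mellin}
Let $w$ be smooth and supported in $\operatorname{supp}\omega$. Suppose that $\int|w|\ll1$, and that the derivatives of $w$ of order $j$ are $O_j(R^{D+j})$. Then
\[
\sum_{\chi\in\Omega}|\E\,\chi(A)w(t)|\ll1,\qquad\sum_{\chi\in\Omega\setminus\cX_e}|\E\,\chi(A)w(t)|\ll(1-\eta)^k.
\]
\end{lemma}

\begin{proof}
The Mellin transform $\widehat w$ is $O(1)$, and the integral of $|\widehat w|$ over $|\xi|>R^2$ is $o(1)$. By independence,
\[
|\E\,\chi(A)w(t)|\leq\int|\widehat w(\xi)|\,|\E\,\chi(Y_e)\xi(Y_e)|^{k-2n}\,d\xi.
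\]
Lemma~\ref{lem:bessel} for $\beta_e$ shows that $\sum_{\chi\in\Omega}|\E\,\chi(Y_e)\xi(Y_e)|^2$ is bounded for each $\xi$, and has bounded integral over $|\xi|\leq R^2$. This gives the first estimate. Now apply~\eqref{eq:gap} to a maximizing sequence. It shows that $|\E\,\chi(Y_e)\xi(Y_e)|\leq1-\eta$ uniformly for $\chi\in\Omega\setminus\cX_e$ and $|\xi|\leq R^2$. This gives the second.
\end{proof}

Choose an even Schwartz function $K$ on $F_\infty$ whose Fourier transform $\widehat K$ is $1$ for $|\lambda|\leq1$ and $0$ for $|\lambda|\geq2$. Put $K_R(s)=R^DK(Rs)$, and define
\[
p_\chi(s)=\E\,\chi(A)\omega(t)K_R(s-t),\qquad\Phi^\natural(u)=\nu_e(u)\sum_{\chi\in\Omega}\overline\chi(u)\,p_\chi(\alpha u/H).
\]
Write $p_e$ for the function $p_\chi$ of the trivial character. By Lemma~\ref{lem:mellin}, $\sum_\chi|p_\chi(s)|\ll(1+|s|)^{-D-1}$. By~\eqref{eq:trivial}, $p_\chi=\overline\chi(c_e)p_e$ for $\chi\in\cX_e$. Hence
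\begin{equation}\label{eq:pointwise}
\Phi^\natural(u)=\nu_e(u)\Bigl(p_e(\alpha u/H)\sum_{\chi\in\cX_e}\overline\chi(c_eu)+O\bigl((1-\eta)^k\bigr)\Bigr).
\end{equation}

\subsection{Comparison with the model}
We need a form of Vinogradov's bilinear estimate.

\begin{lemma}\label{lem:bilinear}
Let $y\leq B'\leq B''/y$ and $\ell^{-O(1)}\leq\varepsilon\leq1$. Suppose that $|c_u|,|c_v'|\leq1$ and
\[
\Bigl|\sum_{|u|\leq B',\ |v|\leq B''}c_uc_v'\,\ee(\vartheta uv)\Bigr|\geq\varepsilon(B'B'')^D.
\]
Then there is $0\neq q\in\cO$ with $|q|\ll\varepsilon^{-2}$ such that $q\vartheta$ is within $O(\varepsilon^{-4}/(B'B''))$ of $0$ in $\T$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz and the large sieve, some ball of radius $1/B''$ contains $\vartheta u$ for $\gg\varepsilon^2B'^D$ values of $u$. Taking differences, we get as many $u$ with $|u|\leq2B'$ and $\vartheta u$ within $2/B''$ of $0$. By counting lattice points, two of them differ by some $q\neq0$ with $|q|\ll\varepsilon^{-2}$. Also one of them, say $u$, has all conjugates $\gg\varepsilon^2B'$. Let $\lambda_0,\lambda_1=O(1/B'')$ represent $\vartheta q$ and $\vartheta u$. Then $\lambda_0u-\lambda_1q$ lies in the inverse different and is $o(1)$, so it is zero. Thus $\lambda_0=\lambda_1q/u$, which has the stated size.
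\end{proof}

\begin{lemma}\label{lem:compare}
After deleting sets of probability $o(1)$ from the blocks, we have $\|\Phi-\Phi^\natural\|_e\ll_k\ell^{2k}R^{-c}$, where $c>0$ depends only on $F$. The deleted sets do not depend on $g$, $\gamma$ or $Y_I$.
\end{lemma}

\begin{proof}
Fix $u_0$, and let $\mathcal S(\theta)$ and $\mathcal S^\natural(\theta)$ be the normalized sums in the definition of $\|\cdot\|_e$. Both vanish unless $u_0$ is prime to $M_e$, so assume that it is. We have
\[
\mathcal S(\theta)=\N M_e\cdot\E\bigl[1_{A\equiv u_0\ (M_e)}\,\omega(t)\,\ee(\theta A)\bigr].
\]
All conductors, periods and annihilators of torsion points below have norm at most $y^{C_1}$, with $C_1$ independent of $k$. So, for $k$ large, $\theta$ has at most one expression
\begin{equation}\label{eq:arc}
\theta=\rho+\lambda\alpha/H,\qquad|\lambda|\leq2R,
\end{equation}
with $\rho$ such a torsion point. In this case let $\q$ be the annihilator of $M_e^2\rho$. Call $\theta$ \emph{major} if it has such an expression with $\N\q\leq R$ and $|\lambda|\leq R$.

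\emph{The sum $\mathcal S$ at other points.} Write $A=A'A''$, where $A'$ is the product of $\lfloor k/4\rfloor$ of the variables. Separate $A'$ and $A''$ in $\omega$ by Mellin inversion, and split according to their classes modulo $M_e$. There are at most $\N M_e$ pairs of classes with product $u_0$. Each gives a bilinear sum as in Lemma~\ref{lem:bilinear}, with $\vartheta=\theta M_e^2$ and $(B'B'')^D\asymp_k\N(H/\alpha)/\N M_e^2$, multiplied by $O_k(\ell^{2k}\N(\alpha/H))$. Apply that lemma with $\varepsilon=R^{-c}$, and use $|q^{-1}|\leq|q|^{D-1}$. For small $c$ we obtain
\begin{equation}\label{eq:minor}
\mathcal S(\theta)\ll_k\ell^{2k}R^{-c}\qquad\text{unless }\theta\text{ is major}.
\end{equation}

\emph{The sum $\mathcal S^\natural$.} On the class of $u_0$, use the fundamental lemma to replace $\nu_e$ by a sum of divisibility conditions. Apply Poisson summation, and then undo the replacement in the resulting mean values. Since $\sum_\chi|p_\chi|$ has a fixed integrable majorant, the total error is $O(1/R)$. The Fourier transform of $p_\chi$ is supported in $|\lambda|\leq2R$. So $\mathcal S^\natural(\theta)=O(1/R)$ unless $\theta$ has the form~\eqref{eq:arc}, in which case
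\begin{equation}\label{eq:modelsum}
\mathcal S^\natural(\theta)=\widehat K(\lambda/R)\sum_{\chi\in\Omega}\tau(\chi)\,\E\bigl[\chi(A)\omega(t)\ee(\lambda t)\bigr]+O(1/R).
\end{equation}
Here $\tau(\chi)$ is the mean value of $\nu_e(u)\overline\chi(u)\ee(\rho u)$ on the class of $u_0$, and $\tau(\chi)\ll1$.

If the annihilator of $\rho$ has a prime factor that is not sifted by $\nu_e$, then $\tau(\chi)=0$. Otherwise, replace $u$ by $uv$ and average over the sifted $v\equiv1$ modulo $M_e$. With $u=u_0+M_ez$ and $v=1+M_ez'$, we get a bilinear form with kernel $\ee(\rho M_e^2zz')$. For the normalized $L^2$ norms this kernel has norm $\N\q^{-1/2}$. Hence $\tau(\chi)\ll\N\q^{-1/2}\log R$. By Lemma~\ref{lem:mellin}, $\mathcal S^\natural(\theta)\ll R^{-1/3}$ if $\N\q>R$. In view of~\eqref{eq:minor}, it remains to treat $\theta$ of the form~\eqref{eq:arc} with $\N\q\leq R$.

\emph{The remaining points.} Now the $\tau(\chi)$ are the Fourier coefficients of $\N M_e\cdot1_{u\equiv u_0}\ee(\rho u)$ on $(\cO/M_e^2\q)^*$, and they vanish for characters that do not factor through this group. Therefore
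\[
\mathcal S(\theta)=\sum_{\chi\bmod M_e^2\q}\tau(\chi)\,\E\bigl[\chi(A)\omega(t)\ee(\lambda t)\bigr].
\]
The characters here that are not in $\Omega$ are ramified at a prime factor of a fixed variable. We shall arrange that they contribute $O(1/R)$. Then~\eqref{eq:modelsum} gives $\mathcal S^\natural=\widehat K(\lambda/R)\mathcal S+O(1/R)$. Since $\widehat K(\lambda/R)=1$ at major points, \eqref{eq:minor} then completes the proof.

For $\p\in\bigcup\mathcal P_e$, put
\[
\Delta(\p)=\sum_A\int_{\widehat G}(1+|\xi|)^{-D-1}\sum_\chi|\E\,\chi(A)\xi(A)|\,d\xi.
\]
Here $A$ runs over the $E(2n+1)$ possible laws of the $A_e$, and $\chi$ runs over the characters ramified at $\p$ with conductor of norm at most $y^{C_1}$. Such a conductor has boundedly many prime factors in $\bigcup\mathcal P_e$. Factoring $A=A'A''$ and applying Cauchy--Schwarz and the large sieve, we get $\sum_\p\Delta(\p)\ll_k\ell^{2k}$. So the number of primes with $\Delta(\p)>R^{-D-2}$ is at most a power of $\ell$.

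Delete from each block the values divisible by one of these primes. Their probability is at most a power of $\ell$ times $y^{-2^{-E}}$. Apply the same large sieve estimate to the changes in the laws of $A'$ and $A''$. It shows that each $\Delta(\p)$ changes by at most a negative power of $y$. So now $\Delta(\p)\leq2R^{-D-2}$ for every prime that divides a value of a block. The Mellin transform of $\omega(t)\ee(\lambda t)$ is $O(R^{D+1}(1+|\xi|)^{-D-1})$, and the fixed variables have boundedly many prime factors. The characters outside $\Omega$ thus contribute $O(1/R)$.
\end{proof}

By Lemmas~\ref{lem:counting} and~\ref{lem:compare}, if the exponent in $R$ is large enough, then
\begin{equation}\label{eq:replace}
\langle\Phi_1,\dots,\Phi_E\rangle=\langle\Phi_1^\natural,\dots,\Phi_E^\natural\rangle+o(1).
\end{equation}

\subsection{The main term}
For $\boldsymbol\chi=(\chi_e)\in\prod\cX_e$, let $\mathfrak S(\boldsymbol\chi)$ be the mean value on $\Lambda$ of
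\[
\prod_e\nu_e(u_e)\,\overline\chi_e(c_eu_e),\qquad u_e=f_e(b)/\alpha_e.
\]

\begin{lemma}\label{lem:local}
We have $\mathfrak S(1)\asymp1$ and $\sum_{\boldsymbol\chi}\mathfrak S(\boldsymbol\chi)=\kappa_2+o(1)$, where $\kappa_2\asymp1$ is positive and independent of $\gamma$ and $Y_I$.
\end{lemma}

\begin{proof}
The mean value is a product of local factors $\mathfrak S_\p(\boldsymbol\chi)$, and $|\mathfrak S_\p(\boldsymbol\chi)|\leq\mathfrak S_\p(1)$. Write $q=\N\p$. We first compute the factors of $\mathfrak S(1)$.

If $\p\nmid M$ and $q\leq R$, then $q\geq d+2$, and
\[
\mathfrak S_\p(1)=(1-1/q)^{-E}\prod_{j=1}^{d+1}(1-j/q).
\]
This is positive and equals $1+O(q^{-2})$. If $\p=\p_e$, then $u_e$ is a uniform coordinate on $\Lambda\otimes\cO_\p$. Modulo $\p$, the other forms are differences of the $d+1$ points obtained by contracting $e$, and are independent of $u_e$. So this factor is positive and independent of $\gamma$. The primes dividing the fixed variables contribute $1+o(1)$ in total. If $\p\in T$, then $\Lambda\otimes\cO_\p$ is parametrized by $b_i=\varpi_\p^{a_i}z_i$ with $z_i\in\cO_\p$. We claim that
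\begin{equation}\label{eq:leading}
f_e(b)/\varpi_\p^{a_e}\equiv z_{i(e)}\pmod{\varpi_\p},
\end{equation}
where $i(e)$ is the index in $e$ for which $a_i$ is smallest. For $f_i$, and for $f_{ij}=b_i+b_j$ with $j-i$ odd, this is clear. For $f_{ij}=b_j-b_i$ with $j-i$ even, it follows from the last condition in~\eqref{eq:cone}. In particular $\mathfrak S_\p(1)=(1-1/q)^{d+1-E}$. All other factors are $1$. Thus $\mathfrak S(1)\asymp1$, and up to $o(1)$ it is independent of $\gamma$ and $Y_I$.

Suppose that some $\chi_e$ is remote. It is ramified at a prime $\p\nmid M$ with $q\leq R$ and $q\to\infty$. All $\chi_{e'}$ have bounded order, so they have conductor exponent at most $1$ there. The argument of Lemma~\ref{lem:counting} over $\cO/\p$, together with the size of Gauss sums, gives $\mathfrak S_\p(\boldsymbol\chi)\ll q^{-1/2}$. Hence $\mathfrak S(\boldsymbol\chi)=o(1)$.

Otherwise, all $\chi_e$ are unramified outside $T$. Let $\p\in T$. The element $c_eu_e=f_e(b)/(\gamma_eg_e)$ differs from the left side of~\eqref{eq:leading} by the $h$th power of a unit of $\cO_\p$. By the choice of $h$, we get $\chi_{e,\p}(c_eu_e)=\chi_{e,\p}(z_{i(e)})$. So $\mathfrak S_\p(\boldsymbol\chi)=\mathfrak S_\p(1)$ if $\prod_{i(e)=i}\chi_{e,\p}$ is trivial for every $i$, and $\mathfrak S_\p(\boldsymbol\chi)=0$ if not. This condition does not involve $\gamma$ or $Y_I$. Up to $o(1)$, the sum over $\boldsymbol\chi$ is therefore a fixed positive integer multiple of $\mathfrak S(1)$.
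\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Insert~\eqref{eq:pointwise} into~\eqref{eq:replace}. The smooth weights vary on the scale $H/\ell^{O_k(1)}$, while the index of $\Lambda$ and the conductors are $y^{O(1)}$. The fundamental lemma and Poisson summation therefore give
\[
\langle\Phi_1,\dots,\Phi_E\rangle=\kappa_2\int W(s)\prod_ep_e(f_e(s))\,ds+O\bigl((1-\eta)^k\bigr)+o(1).
\]
Here we bounded the error terms from~\eqref{eq:pointwise} using $\nu_e\geq0$ and $\mathfrak S(1)\ll1$.

It remains to sum over $\gamma$. For $s\in f_e(\operatorname{supp}W)$, put $w(t)=\omega(t)K_R(s-t)$. Fourier expansion on $G/\Gamma_e$ gives
\[
\sum_{\gamma_e}p_e(s)=\frac1{\vol(G/\Gamma_e)}\sum_{\xi\in\Gamma_e^\perp}\widehat w(\xi)\,\E\,\xi(g_ec_eA_e/H).
\]
The trivial character contributes $\widehat w(1)=1/\N s+o(1)$ to the sum on the right. As in the proof of Lemma~\ref{lem:mellin}, Lemma~\ref{lem:bessel} and~\eqref{eq:gap} show that the others contribute $O((1-\eta)^k)$. Hence
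\[
\E[\mathcal N_W\mid Y_I]=\frac{\kappa_1\kappa_2}{\prod_e\vol(G/\Gamma_e)}\Bigl(\int_ZW\,d\sigma+O\bigl(k^{DE}(1-\eta)^k\bigr)+o(1)\Bigr).
\]
The error is $O(k^{-n-1})$.
\end{proof}

\section{Positivity}\label{sec:gram}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
We derive a contradiction to~\eqref{eq:contra}. Consider the functions on $Z$ obtained by multiplying $\varphi_1(x_1(s))\cdots\varphi_d(x_d(s))$, for $\varphi\in\mathcal F^d$, by a monomial of degree at most $n$ in the coordinates of the $\Log f_i(s)$ and $\Log f_{i-1,i}(s)$. In the coordinates $s_0,x_1,\dots,x_d$, Lemma~\ref{lem:independent} shows that they are linearly independent on every nonempty open set. Fix a nonzero $W\geq0$ in $C_c^\infty(Z)$, and a basis $(\psi_a)$ of their span that is orthonormal for $W\,d\sigma$. These choices are independent of $y$ and $k$. We apply Proposition~\ref{prop:count} to the functions $W\psi_a\psi_{a'}$.

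By Dirichlet's unit theorem, $\Log$ restricts to an isomorphism $\Gamma_e\otimes\R\to\R^{r_1+r_2}$. Let $\iota_e$ be its inverse, and let $\pi_e=1-\iota_e\Log$. This is an endomorphism of $V$ that kills $\Gamma_e$. Fix $g$, and put
\[
u_e(Y,s)=\pi_e(g_e)+\sum_{j=1}^k\pi_e(Y_{e,j})+\iota_e\Log\bigl(Hf_e(s)\bigr).
\]
If $b$ satisfies~\eqref{eq:system}, then $u_e(Y,b/H)$ is the class of $f_e(b)$ in $V$. By~\eqref{eq:relation} and~\eqref{eq:xb}, the function
\begin{equation}\label{eq:Psi}
\Psi(Y,s)=\sum_\varphi Q_\varphi\bigl((u_{i-1}-u_i,\ u_{i-1,i}-u_i)_{1\leq i\leq d}\bigr)\prod_{i=1}^d\varphi_i(x_i(s))
\end{equation}
then vanishes at $s=b/H$.

Write $\Psi=\sum_a\Psi_a(Y)\psi_a(s)$. Since the $Q_\varphi$ have degree at most $n$, each $\Psi_a$ is a sum of functions of at most $n$ of the variables $Y_{e,j}$. These variables are independent, so there is an orthogonal decomposition $\Psi_a=\sum_{|I|\leq n}\Psi_{a,I}$ in which $\Psi_{a,I}$ depends only on $Y_I$ (see~\cite{ES}). Conditioning each term on $Y_{I\cup I'}$, we find
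\begin{align*}
0&=\frac1\kappa\sum_{a,a',I,I'}\E\bigl[\Psi_{a,I}\Psi_{a',I'}\,\mathcal N_{W\psi_a\psi_{a'}}\bigr]\\
&=\sum_{a,I}\|\Psi_{a,I}\|_2^2+O(k^{-n-1})\Bigl(\sum_{a,I}\|\Psi_{a,I}\|_2\Bigr)^2.
\end{align*}
There are $O(k^n)$ pairs $(a,I)$. By Cauchy--Schwarz, the last line is $(1+O(1/k))\sum\|\Psi_{a,I}\|_2^2$. So, for $k$ large, $\Psi$ vanishes identically. This holds for each of the boundedly many $g$.

Now fix a value of $Y$. By the linear independence noted above, each term $Q_\varphi(\cdots)$ in~\eqref{eq:Psi} vanishes, even with the $\Log(Hf_e(s))$ replaced by arbitrary vectors. This term is a polynomial of degree at most $n$ in the exponents $a_i(\p)$, and it vanishes on the product of the grids. So it vanishes for all real $a_i(\p)$, where $a_{i-1,i}$ is extended linearly from the cone.

We have shown that $Q_\varphi$ vanishes on an affine subspace of $V^{2d}$. Since it is homogeneous, it vanishes on the parallel linear subspace. That subspace contains the points $(u_{i-1}-u_i,\ u_{i-1,i}-u_i)_i$ with
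\[
u_e\in\sum_{\p\in T}a_e(\p)\varpi_\p+\cO^*\otimes\R,\qquad a(\p)\in\R^{d+1}.
\]
By~\eqref{eq:cone}, $a_{i-1,i}(\p)$ is $a_{i-1}(\p)$ if $(\p,i)\in\Pi$, and is $a_i(\p)$ otherwise. These points therefore fill out $V_\Pi\cap(\cO_T^*\otimes\R)^{2d}$. This contradicts~\eqref{eq:contra}.
\end{proof}

\end{document}
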